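\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,paralist}

\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\Kb}{\overline K}
\newcommand{\kb}{\overline k}
\newcommand{\sbar}{\overline s}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{introtheorem}{Theorem}
\theoremstyle{definition}
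\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On good reduction of motives over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a N\'eron--Ogg--Shafarevich criterion for the motives of smooth projective varieties over
number fields, at all primes above a bound that depends only on the dimension and the degree. If a
cohomology group is unramified at such a prime, then up to a Tate twist it is a direct summand of the
cohomology of a variety with good reduction there. For fibres of log smooth families no bound on
the prime is needed.
\end{abstract}
\maketitle

\section{Introduction}
A smooth projective variety over a number field $K$ has \emph{good reduction} at a finite place $v$
if it extends to a smooth projective scheme over the local ring of $v$. Its $\ell$-adic cohomology is
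then unramified at $v$ for all $\ell$ prime to $v$. For abelian varieties the converse is the
criterion of N\'eron--Ogg--Shafarevich \cite{ST}. For general varieties the converse is false, as one
sees from a curve with bad reduction whose Jacobian has good reduction.

In this example the cohomology still comes from \emph{some} variety with good reduction, and one
expects the criterion to hold for motives (cf.\ \cite[\S12]{Serre}). The main result of this article
confirms this when the residue characteristic is large in terms of dimension and degree (see
Theorem~\ref{thm:main} and Corollary~\ref{cor:degree}). Motives are taken in the sense of Andr\'e
\cite{Andre}.

\begin{introtheorem}
For all $n$ and $d$ there is a constant $p_0=p_0(n,d)$ with the following property. Let $X$ be a
smooth, geometrically connected projective variety of dimension $n$ and degree at most $d$ over a
number field $K$. Let $v$ be a place of residue characteristic $p>p_0$, and assume that
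$H^i(X_{\Kb},\bQ_\ell)$ is unramified at $v$ for one $\ell\neq p$. Then there are an integer $r$ and
a smooth projective variety $Y$ over $K$ with good reduction at $v$, such that $h^i(X)(-r)$ is a
direct summand of $h^{i+2r}(Y)$.
\end{introtheorem}

In particular, the Galois representations and the Hodge structure of $h^i(X)(-r)$ are direct summands
of those of $Y$. The content of the theorem lies in the uniformity of $p_0$. It is independent of
$K$, of the ramification of $v$, and of the height of $X$, so the theorem applies at places where $X$
has bad reduction. No extension of $K$ is required, and the other cohomology groups of $X$ may be
ramified.

The earlier criteria of this kind known to us concern special classes of varieties. For motives
attached to abelian varieties one can appeal to the classical criterion (see e.g.\ \cite{Paugam}).
Liedtke and Matsumoto \cite{LM} treat K3 surfaces, assuming potential semistable reduction and
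allowing an unramified extension. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} prove an analogue
for hyperk\"ahler manifolds over a disc. The last two results construct a smooth model of the given
variety or of a birational one. Already for even-dimensional nodal degenerations and for Calabi--Yau
threefolds such smooth fillings need not exist (see \cite{Voisin}, \cite{CvS}, \cite{LN}). Our
variety $Y$ has in general much larger dimension than $X$.

We place $X$ in a family over $\bG_m$ whose local system has trivial monodromy in the residue disc of
the given point. The associated perverse sheaf $P$ is an object of the Tannakian convolution category
of Gabber and Loeser \cite{GL}. If $\chi$ is its dimension, then
\[
P\cong \det(P)*\textstyle\bigwedge^{\chi-1}P^\vee ,
\]
and $\det(P)$ turns out to be a skyscraper sheaf. The right hand side therefore comes from a second
family, built from the $(\chi-1)$-st power of the total space of the first. For a general coordinate
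on the base, this second family is smooth over the residue disc in question. The theorem of the fixed
part then compares the motives of the two fibres.

The bound $p_0$ is only used to find a log smooth model of a family containing $X$. For this we spread
out a toroidalization from characteristic zero, as Denef does in his proof of the Ax--Kochen theorem
\cite{Denef}. Whenever such a model is available, the criterion holds in every residue characteristic
(see Theorem~\ref{thm:log}). For general $X$ the primes $p\leq p_0$ remain open. A proof for them
would show that unramified cohomology is pure, which is a case of the weight--monodromy conjecture.

Section~\ref{sec:prep} collects what we need on motives and on convolution, and Section~\ref{sec:main}
contains the proof. In Section~\ref{sec:appl} we give applications to families without unipotent
monodromy and to hypersurfaces. The latter holds for all odd primes (see Theorem~\ref{thm:node}):

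\begin{introtheorem}
Let $X$ be a smooth hypersurface of even dimension $n$ over a number field. If its reduction at a
place $v\nmid 2$ has a single singular point, which is an ordinary double point, then $h^n(X)$ has
potentially good reduction at $v$.
\end{introtheorem}

\section{Preparations}\label{sec:prep}
In all that follows $K\subset\bC$ is a number field and $\Kb\subset \bC$ is its algebraic closure. For
a finite place $v$ we write $R\subset K$ for its local ring, $k$ for the residue field and $p$ for the
characteristic of $k$. We fix an extension of $v$ to $\Kb$. A $\Kb$-point $c$ of a proper $R$-scheme
then has a \emph{reduction} $\overline c$, which is a $\kb$-point.

\subsection{Motives with good reduction}
We use Andr\'e's category of pure motives over $K$, whose morphisms are the motivated correspondences.
It is a graded, semisimple Tannakian category over $\bQ$, and its Betti and $\ell$-adic realizations
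are exact and faithful (\cite[Th\'eor\`eme 0.4]{Andre}). Algebraic correspondences are motivated. The
morphisms over $K$ are the Galois invariant morphisms over $\Kb$ (\cite[2.5 and 4.6]{Andre}). The
motive of a smooth projective $K$-scheme $X$ is written $h(X)=\bigoplus h^i(X)$.

\begin{definition}\label{def:good}
A motive $M$ over $K$ has \emph{good reduction} at $v$ if it is a direct summand of a finite sum of
motives $h(\cY_K)(r)$, with $\cY$ smooth and projective over $R$. It has \emph{potentially good
reduction} if this holds over a finite extension of $K$, at a place above $v$.
\end{definition}

Good reduction is preserved by direct sums, tensor products and Tate twists. By semisimplicity it
also passes to submotives and quotients.

\begin{lemma}\label{lem:basic}
Let $M$ be a motive over $K$.
\begin{compactenum}[(a)]
\item If $M$ has weight $i$ and good reduction at $v$, then $M(-r)$ is a direct summand of
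$h^{i+2r}(Y)$ for some $r$ and some geometrically connected $Y$ with good reduction at $v$.
\item Let $K'/K$ be a finite extension in which $v$ is inert. If $M_{K'}$ has good reduction at the
place above $v$, then $M$ has good reduction at $v$.
\end{compactenum}
\end{lemma}
\begin{proof}
(a) Let $M$ be a summand of $\bigoplus_j h(\cY_{j,K})(r_j)$ with connected $\cY_j$, and fix
$r>\max r_j$. Embed $\coprod\cY_j$ into a projective space over $R$ in which each $\cY_j$ has
codimension greater than $r-r_j$. The blow-up of this subscheme is smooth and projective over $R$.
The motive of its generic fibre contains $\bigoplus_j h(\cY_{j,K})(r_j-r)$.

(b) The local ring $R'$ of $K'$ is finite \'etale over $R$. Choose a monomorphism
$u\colon M_{K'}\to\bigoplus_j h(\cY_{j,K'})(r_j)$ with $\cY_j$ smooth and projective over $R'$, and
regard the $\cY_j$ as smooth projective $R$-schemes. Then $\cY_j\otimes_R\Kb$ is the disjoint union
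of the conjugates of $\cY_{j}\otimes_{R'}\Kb$. The conjugates of $u$ are the components of a Galois
invariant monomorphism $M_{\Kb}\to\bigoplus_j h(\cY_j\otimes_R\Kb)(r_j)$, which descends to $K$.
\end{proof}

Every finite extension of $k$ is the residue field of some $K'$ as in (b): lift the minimal polynomial
of a generator. Replacing $K$ by such a $K'$ will be called \emph{enlarging $k$}. This changes neither
the inertia group at $v$ nor the question of good reduction. It allows us to make general choices on
special fibres.

\subsection{Families of motives}
\begin{definition}
Let $U$ be a smooth quasi-projective $K$-scheme. A \emph{family of motives} on $U$ is a triple
$M=(f,i,\gamma)$, where $f\colon\cX\to U$ is smooth and projective of pure relative dimension $n$,
$i$ is an integer, and $\gamma\in\CH^n(\cX\times_U\cX)_\bQ$. For a point $u$ of $U$ with values in a
number field, $M_u$ denotes the image of $\gamma_u\colon h^i(\cX_u)\to h^i(\cX_u)$.
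\end{definition}

The Betti realizations of the $M_u$ form a local system $V\subseteq R^if_*\bQ$ on $U(\bC)$. Their
$\ell$-adic realizations form a lisse sheaf $V_\ell\subseteq R^if_*\bQ_\ell$ on $U$. By
\cite[4.2.6]{Deligne}, the local systems $R^if_*\bQ$ and $V$ are semisimple. Families can be pulled
back along morphisms of smooth bases.

\begin{remark}\label{rem:modification}
Let $f'\colon\cX'\to U$ be smooth and projective, and let $\mu\colon\cX'\to\cX$ be a $U$-morphism
which is birational on all fibres. Since $\mu_*\mu^*=\id$, the family
$(f',i,(\mu\times\mu)^*\gamma)$ has the same fibres and local systems as $M$, up to isomorphism.
\end{remark}

The next lemma turns a relation between local systems into a statement on good reduction. Its proof is
the argument behind Andr\'e's deformation principle \cite[Th\'eor\`eme 0.5]{Andre}. Put
$\Lambda:=\overline\bQ_\ell$ for some prime $\ell$.

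\begin{lemma}\label{lem:fixed}
Let $M=(f,i,\gamma)$ be a family of motives on a geometrically connected curve $U$. Let
$g_j\colon Y_j\to U$ be finitely many smooth projective morphisms, of pure relative dimensions $d_j$.
Assume that every irreducible summand of $V\otimes\Lambda$ occurs in some $R^ag_{j*}\Lambda$. Let
$s,x\in U(K)$. If $M_x$ and all the motives $h(Y_{j,x})$ and $h(Y_{j,s})$ have good reduction at $v$,
then so does $M_s$.
\end{lemma}
\begin{proof}
Choose a smooth projective compactification $Z_j$ of $Y_j\times_U\cX$ over $K$. For $u\in U(K)$
consider
\[
\rho_{j,u}\colon h(Z_j)\longrightarrow h(Y_{j,u})\otimes h(\cX_u)\longrightarrow h(Y_{j,u})\otimes M_u .
\]
The first map is restriction, and the second is induced by the projection to $h^i$ and by
$\gamma_u$. Let $I_{j,u}$ be the image of $\rho_{j,u}$, and put $L_j:=\bigoplus_aR^ag_{j*}\bQ$.

By the theorem of the fixed part \cite[4.1.1]{Deligne}, the Betti realization of the first map has
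the monodromy invariants as its image. By semisimplicity, the realization of $I_{j,u}$ is thus the
space of invariants in $(L_j\otimes V)_u$. A class on $Z_j$ defines a flat section of $L_j\otimes V$,
which vanishes at one point if and only if it vanishes everywhere. Hence the kernel of $\rho_{j,u}$
does not depend on $u$, and $I_{j,s}\cong I_{j,x}$. As a submotive of $h(Y_{j,x})\otimes M_x$, this
motive has good reduction.

The Poincar\'e pairing on $Y_{j,s}$ gives a morphism
\[
\bigoplus_j h(Y_{j,s})(d_j)\otimes I_{j,s}\longrightarrow M_s .
\]
Its Betti realization is the fibre at $s$ of the evaluation map
$\bigoplus_j L_j\otimes\operatorname{Hom}(L_j,V)\to V$, which is surjective by assumption. So $M_s$ is
a quotient of a motive with good reduction.
\end{proof}

\subsection{Convolution on the multiplicative group}
We work with constructible complexes of $\Lambda$-sheaves on $\bG_{m,\Kb}$, and view them on $\bC^*$
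when arguing topologically. The convolution of two complexes is $A*B:=Rm_!(A\boxtimes B)$, where $m$
is the multiplication. Let $\iota$ be the inversion of $\bG_m$ and $\delta_e$ the skyscraper sheaf at
$e$.

A simple perverse sheaf is either some $\delta_e$, with Euler characteristic one, or of the form
$j_*L[1]$ for an irreducible local system $L$ on a dense open subset. In the second case the Euler
characteristic is $\sum_{c\in\bG_m}\rk(T_c-1)$, where $T_c$ is the local monodromy of $L$ at $c$. A
perverse sheaf is \emph{negligible} if its Euler characteristic is zero. We use the following theorem
of Gabber and Loeser \cite{GL}; see also \cite[Chapters 2 and 3]{Katz}, and \cite{Kraemer} for
characteristic zero.

\begin{theorem}\label{thm:GL}
If $A$ and $B$ are perverse, then ${}^pH^a(A*B)$ is negligible for $a\neq0$. Convolution makes the
category of perverse sheaves modulo negligible ones into a Tannakian category over $\Lambda$. Its unit
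is $\delta_1$, the dual of $A$ is $A^\vee=\iota^*\mathbb DA$, and the dimension of $A$ is its Euler
characteristic.
\end{theorem}

Now let $U\subseteq\bP^1_K$ be an open subset containing $0$ and $\infty$, and let $F$ be a
geometrically semisimple lisse $\Lambda$-sheaf on $U$. Let $\Gamma\subset\Kb^*$ be the set of points at
which $F$ has non-trivial local monodromy. Define the perverse sheaf $P:=j_*F[1]$ on $\bG_{m,\Kb}$ and
put $\chi:=\sum_{c\in\Gamma}\rk(T_c-1)$. If $\Gamma$ is non-empty, then it has at least two elements,
so $\chi\geq2$.

\begin{proposition}\label{prop:det}
Assume $\Gamma\neq\emptyset$. Then there is an element $e\in K^*$, which is a product of $\chi$ not
necessarily distinct elements of $\Gamma$, with the following property. On a dense open subset, every
non-constant irreducible summand of $F_{\Kb}$ is a subquotient of a cohomology sheaf of
$\delta_e*(P^\vee)^{*(\chi-1)}$.
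\end{proposition}

\begin{proof}
We first locate the singularities of the powers of $P$.

\begin{claim}\label{clm:powers}
For $a\geq1$ the cohomology sheaves of $P^{*a}$ are locally constant outside the set $\Gamma^a$ of
products of $a$ elements of $\Gamma$. Their monodromy at $0$ and $\infty$ is unipotent.
\end{claim}
\begin{proof}
This is clear for $a=1$. Suppose that it holds for $A=P^{*a}$. The complex $A*P$ is the direct image
with compact supports of $A(x)\otimes P(t/x)$ under $(x,t)\mapsto t$. For $t\notin\Gamma^{a+1}$ the
finite sets $\Gamma^a$ and $t\Gamma^{-1}$ are disjoint, so the situation is locally trivial in $t$.

Fix $\varepsilon>0$ smaller than all absolute values of elements of $\Gamma^a$. Restrict $t$ to a
circle $|t|=\rho$, where $\rho/\varepsilon$ is smaller than all absolute values of elements of
$\Gamma$. On the closed region $|x|\geq\varepsilon$ the factor $P(t/x)$ is constant, because $F$ is
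lisse at $0$. This region therefore contributes a constant complex on the circle. On the open region
$|x|<\varepsilon$ the complex $A$ is an iterated extension of shifts of the constant sheaf. In the
coordinates $y=t/x$ and $t$, this region is the product of $\{|y|>\rho/\varepsilon\}$ with the circle,
and the second factor is $P(y)$. So it contributes an iterated extension of constant complexes. Hence
the monodromy of $A*P$ at $0$ is unipotent. The case of $\infty$ follows by applying $\iota$.
\end{proof}

In the Tannakian category, $\det(P)=\bigwedge^\chi P$ is a one-dimensional summand of $P^{*\chi}$. It
is represented by a simple constituent $Q$ of ${}^pH^0(P^{*\chi})$ with Euler characteristic one. We
show that $Q$ is a skyscraper sheaf. The argument is the usual reducibility criterion for
hypergeometric groups (cf.\ \cite[Section 3]{BH} and \cite[Chapter 8]{Katz}).

Suppose that $Q=j_*L[1]$. Then $L$ has exactly one singular point $c\in\bG_m$, and $\rk(T_c-1)=1$.
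Its monodromy group is thus generated by two operators $\alpha=T_0$ and $\beta=T_\infty^{-1}$ with
$\rk(\alpha-\beta)=1$. Both are unipotent by Claim~\ref{clm:powers}. In particular $L$ has rank at
least two. On the hyperplane $H=\ker(\alpha-\beta)$ the singular operators $\alpha-1$ and $\beta-1$
agree. If they are not injective on $H$, then $\alpha$ and $\beta$ have a common fixed vector.
Otherwise $(\alpha-1)H$ is the image of both $\alpha-1$ and $\beta-1$, so it is an invariant
hyperplane. Either case contradicts the irreducibility of $L$.

Therefore $Q=\delta_e$, and $e\in\Gamma^\chi$ by Claim~\ref{clm:powers}. Since $F$ is defined over $K$,
we have $\tau^*P\cong P$ for all $\tau\in\Gal(\Kb/K)$. As $\tau^*$ is a tensor functor, this gives
$\tau^*\delta_e\cong\delta_e$. Thus $e\in K^*$.

For an object of dimension $\chi$ in a Tannakian category, contraction is an isomorphism
$\det(P)*\bigwedge^{\chi-1}P^\vee\cong P$. So, modulo negligible objects, $P$ is a direct summand of
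$\delta_e*(P^\vee)^{*(\chi-1)}$. If $L$ is a non-constant irreducible summand of $F_{\Kb}$, then
$j_*L[1]$ is not negligible. It is therefore a constituent of
${}^pH^0(\delta_e*(P^\vee)^{*(\chi-1)})$, and restriction to a dense open subset finishes the proof.
\end{proof}

\section{Main theorem}\label{sec:main}
We formulate the criterion for the fibres of an arbitrary family. The proof proceeds from families
over a curve to log smooth families, and from there to the general case.

\subsection{Notation and formulation of the theorem}
\begin{theorem}\label{thm:main}
Let $S$ be a smooth quasi-projective $\bQ$-scheme and $M=(f,i,\gamma)$ a family of motives on $S$,
where $f$ has geometrically connected fibres. Then there is a constant $p_0$ such that for every
number field $K$, every $s\in S(K)$ and every place $v$ of residue characteristic $p>p_0$ the
following are equivalent:
\begin{compactenum}[(a)]
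\item The $\ell$-adic realization of $M_s$ is unramified at $v$ for some $\ell\neq p$.
\item The $\ell$-adic realization of $M_s$ is unramified at $v$ for all $\ell\neq p$.
\item The motive $M_s$ has good reduction at $v$.
\end{compactenum}
\end{theorem}

\begin{corollary}\label{cor:degree}
There is a constant $p_0(n,d)$ such that for $p>p_0(n,d)$ the same equivalences hold for all motives
$h^i(X)$, where $X$ is a smooth, geometrically connected projective variety of dimension $n$ and
degree at most $d$ over a number field.
\end{corollary}
\begin{proof}
The linear span of $X$ has dimension at most $n+d-1$. The varieties in question are therefore
parametrized by an open subscheme of finite type of the Hilbert scheme of $\bP^{n+d-1}_\bQ$. Stratify
it by smooth subschemes and apply Theorem~\ref{thm:main} to the universal families, with $\gamma$ the
diagonal and $0\leq i\leq 2n$.
\end{proof}

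Together with Lemma~\ref{lem:basic}(a), this is the first theorem of the introduction.

\begin{remark}
The correspondences which exhibit $M_s$ as a direct summand are motivated. We do not show that they
are algebraic. This would follow from the Lefschetz standard conjecture.
\end{remark}

By an \emph{snc pair} $(B,D)$ over a ring we mean a smooth projective scheme $B$ with a divisor $D$
that has strict normal crossings relative to the ring. We call $f\colon(\cX,E)\to(B,D)$ a \emph{log
smooth} morphism of snc pairs if $f^{-1}(D)\subseteq E$ as sets, and if the map of relative
logarithmic differentials
\begin{equation}\label{eq:logsmooth}
f^*\Omega^1_B(\log D)\longrightarrow\Omega^1_{\cX}(\log E)
\end{equation}
is locally split injective. By \cite[3.12]{Kato89} this is log smoothness for the divisorial log
structures. Such an $f$ is smooth over $B^\circ:=B\setminus D$.

\begin{theorem}\label{thm:log}
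Let $v$ be any finite place of $K$, and let $f\colon(\cX,E)\to(B,D)$ be a log smooth morphism of snc
pairs over $R$. Let $M=(f,i,\gamma)$ be a family of motives on $B^\circ_K$ and $s\in B^\circ(K)$. If
the $\ell$-adic realization of $M_s$ is unramified at $v$ for some $\ell\neq p$, then $M_s$ has good
reduction at $v$.
\end{theorem}

\subsection{Families over a curve}
The following proposition is the central step. It makes no assumption on $p$ or on the singularities
of the fibre over $\sbar$.

\begin{proposition}\label{prop:curve}
Let $C$ be a smooth projective curve over $R$ with geometrically connected fibres, and let $W$ be a
smooth projective $R$-scheme of pure dimension. Let $f\colon W\to C$ be a morphism which is smooth
over the generic point of $C_k$. Let $M=(f,i,\gamma)$ be a family of motives on a dense open subset
$U\subseteq C_K$ over which $f$ is smooth, and let $s\in U(K)$. Assume that $V$ has trivial local
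monodromy at all points of $C(\Kb)$ with reduction $\sbar$. Then $M_s$ has good reduction at $v$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset C(\kb)$ be the finite set consisting of $\sbar$, the critical values of $f_{\kb}$,
and the reductions of the points outside $U$. After enlarging $k$, all its points are rational.

\smallskip\noindent\emph{Reduction to $C=\bP^1_R$.}
Take a line bundle of large degree on $C$. After enlarging $k$, its restriction to $C_k$ has a section
whose divisor is reduced and meets $\Sigma$ exactly in $\sbar$, and a second section with no zero in
common with the first. Both lift to $C$. They define a finite morphism $\varphi\colon C\to\bP^1_R$
which is \'etale over $\varphi(\sbar)$. In particular $\varphi\circ f$ is smooth over the generic
point of $\bP^1_k$.

Let $U'\subseteq\bP^1_K$ be the largest open subset over which $\varphi$ is \'etale and whose preimage
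lies in $U$. Over $U'$ the scheme $W\times_CW$ is open and closed in $W\times_{\bP^1}W$. Extending
$\gamma$ by zero gives a family $M'$ on $U'$ with local system $\varphi_*V$.

Consider a point of $\bP^1(\Kb)$ with reduction $\varphi(\sbar)$. Exactly one of its preimages has
reduction $\sbar$. The others reduce to points outside $\Sigma$, and hence lie in $U$. It follows that
$\varphi_*V$ has trivial monodromy at this point, and also that $\varphi(s)\in U'$. Since $M_s$ is a
direct summand of $M'_{\varphi(s)}$, we may replace $f$ by $\varphi\circ f$. From now on $C=\bP^1_R$,
and $\Sigma$ refers to the new family.

\smallskip\noindent\emph{Choice of a coordinate.}
Let $\Gamma\subset\bP^1(\Kb)$ be the set of points with non-trivial local monodromy, and put
$\chi:=\sum_{c\in\Gamma}\rk(T_c-1)$. By assumption its reduction satisfies
$\overline\Gamma\subseteq\Sigma\setminus\{\sbar\}$.

If $\Gamma$ is empty, then $V$ is constant. In this case apply Lemma~\ref{lem:fixed} to the identity of
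$U$ and to a point $x$ with $\overline x\notin\Sigma$, which exists after enlarging $k$. So assume that
$\Gamma\neq\emptyset$, and put $N:=\chi-1\geq1$.

\begin{claim}\label{clm:coordinate}
After enlarging $k$, there is a coordinate $z$ on $\bP^1_R$ such that $z(\Sigma)\subset k^*$ and
\begin{equation}\label{eq:generic}
z(\sbar)\,z(b_1)\cdots z(b_N)\neq z(c_1)\cdots z(c_\chi)
\qquad\text{for all } b_j\in\Sigma \text{ and } c_j\in\overline\Gamma .
\end{equation}
\end{claim}
\begin{proof}
Start with a coordinate $t$ which is finite on $\Sigma$, and try $z=(t-u)/(t-u')$. For a given choice
of the $b_j$ and $c_j$ write
\[
[\sbar]+\sum_j[b_j]-\sum_j[c_j]=\sum_{a\in\Sigma}n_a[a].
\]
Since $\sbar\notin\overline\Gamma$, we have $n_{\sbar}\geq1$. So the rational function
$g(T):=\prod_a(t(a)-T)^{n_a}$ is not constant. Equality in \eqref{eq:generic} means
$g(\overline u)=g(\overline u')$, which fails for general $(\overline u,\overline u')$. There are only
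finitely many choices of the $b_j$ and $c_j$. Any lift of a sufficiently general pair therefore works.
\end{proof}

Use $z$ to identify $\bP^1\setminus\{0,\infty\}$ with $\bG_m$. The points $0$ and $\infty$ lie in $U$,
so Proposition~\ref{prop:det} applies to $F=V_\ell\otimes\Lambda$. It yields an element $e$, which lies
in $R^*$ because all elements of $\Gamma$ are units at $v$. Consider the finite set
\[
\Xi:=\{\,\overline e/(b_1\cdots b_N)\mid b_1,\dots,b_N\in\Sigma\,\}\subset k^* .
\]
As $\overline e$ is a product of $\chi$ elements of $\overline\Gamma$, \eqref{eq:generic} shows that
$\sbar\notin\Xi$.

\smallskip\noindent\emph{The second family.}
Put $W^\circ:=f^{-1}(\bG_m)$ and define
\[
\sigma\colon(W^\circ)^N\longrightarrow\bG_{m,R},\qquad
(w_1,\dots,w_N)\longmapsto \frac{e}{f(w_1)\cdots f(w_N)} .
\]
By semisimplicity and Poincar\'e duality, the dual of the local system $F_{\Kb}$ is a summand of some
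$R^af_*\Lambda|_U$. The decomposition theorem \cite[6.2.5]{BBD} for $f_{\Kb}$ then shows that $P^\vee$
is, up to a shift, a direct summand of $R(\iota\circ f|_{W^\circ})_!\Lambda$. By the K\"unneth formula,
$\delta_e*(P^\vee)^{*N}$ is a direct summand of a shift of $R\sigma_!\Lambda$. So
Proposition~\ref{prop:det} gives:
\begin{equation}\label{eq:occurs}
\begin{minipage}{0.82\textwidth}
On a dense open subset of $\bG_{m,\Kb}$, every non-constant irreducible summand of $V\otimes\Lambda$ is
a subquotient of some $R^a\sigma_!\Lambda$.
\end{minipage}
\end{equation}

We now compactify $\sigma$. Let $G\subset\bG_m^N$ be the torus $x_1\cdots x_N=1$. Choose a smooth
projective toric $R$-scheme $Z$ with torus $G$, on which all $x_j$ extend to morphisms $Z\to\bP^1$. Any
smooth projective fan on whose cones none of the linear forms $x_j$ changes sign will do. The orbit
closures $Z_\tau\subseteq Z$, including $Z$ itself, are smooth over $R$. Define
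\[
\cY_\tau\subseteq Z_\tau\times W^N\times\bG_m
\]
as the scheme of triples $(y,w,t)$ with
\[
f(w_1)=e\,t^{-1}x_1(y)\qquad\text{and}\qquad f(w_j)=x_j(y)\quad\text{for }2\leq j\leq N .
\]
These are $N$ equations with values in $\bP^1$. The projection $g_\tau\colon\cY_\tau\to\bG_{m,R}$ is
projective. For $Z_\tau=Z$, the open subset where $y\in G$ is isomorphic to $(W^\circ)^N$, and on it
$g_\tau$ equals $\sigma$.

\begin{claim}\label{clm:smooth}
There is an open subset $\Omega\subseteq\bG_{m,R}$ containing $\bG_{m,k}\setminus\Xi$, over which each
$g_\tau$ is smooth of pure relative dimension.
\end{claim}
\begin{proof}
Let $(y,w,t)$ be a $\kb$-point of $\cY_\tau$ with $t\notin\Xi$, and put $b_j:=f(w_j)$. Since $g_\tau$
is proper, it suffices to show that the differential of the $N$ equations,
\[
T_yZ_{\tau,\kb}\oplus\bigoplus_jT_{w_j}W_{\kb}\longrightarrow\bigoplus_jT_{b_j}\bP^1_{\kb},
\]
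is surjective. Let $J$ be the set of indices $j$ for which $df$ vanishes at $w_j$. The summands with
$j\notin J$ are in the image. For $j\in J$ we have $b_j\in\Sigma\subset k^*$.

If $J$ contained all indices, then all $x_j$ would be units at $y$, with product one. This would give
$t=\overline e/(b_1\cdots b_N)\in\Xi$. Hence $J$ is a proper subset, and the projection $G\to\bG_m^J$
is split surjective. The maps $x_j$ are $G$-equivariant, and $b_j\in\bG_m$ for $j\in J$. Therefore the
tangent vectors at $y$ which come from the action of $G$ already map onto
$\bigoplus_{j\in J}T_{b_j}\bP^1_{\kb}$.
\end{proof}

\smallskip\noindent\emph{Conclusion of the proof.}
The complement of $(W^\circ)^N$ in its compactification is the union of the $\cY_\tau$ for which
$Z_\tau$ is a divisor. The non-empty intersections of these are again of the form $\cY_\tau$. By the
Mayer--Vietoris resolution of the extension by zero, every irreducible subquotient of
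$R^a\sigma_!\Lambda$ on $\Omega_{\Kb}$ occurs in some $R^bg_{\tau*}\Lambda$.

Restrict everything to $U\cap\Omega_K$, and add the identity of this curve to the morphisms $g_\tau$.
It accounts for the constant summands of $V$. By \eqref{eq:occurs}, the assumption of
Lemma~\ref{lem:fixed} on local systems is then satisfied.

After enlarging $k$, pick $x\in\bG_m(R)$ with $\overline x\notin\Sigma\cup\Xi$. Then $x\in U(K)$, and
$f^{-1}(x)$ is smooth over $R$. So $M_x$ has good reduction. Since neither $\sbar$ nor $\overline x$
lies in $\Xi$, both sections $s$ and $x$ factor through $\Omega$. By Claim~\ref{clm:smooth}, the
schemes $g_\tau^{-1}(s)$ and $g_\tau^{-1}(x)$ are smooth and projective over $R$.
Lemma~\ref{lem:fixed} now shows that $M_s$ has good reduction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:log}}\label{ssec:log}
Extend $s$ to a section of $B$. If $\sbar\notin D$, then $\cX_s$ has good reduction and there is
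nothing to prove. Assume that $\sbar\in D$. We reduce to Proposition~\ref{prop:curve} in four steps:
\begin{compactenum}[(a)]
\item We pass a curve through $s$ on which the boundary is \'etale over $R$.
\item We compare the inertia group at $v$ with a local monodromy group of this curve.
\item We kill this monodromy by a cyclic cover of degree prime to $p$.
\item We make the total space of the pulled back family smooth over $R$.
\end{compactenum}

\smallskip\noindent\emph{Step (a).}
Suppose that $s$ meets two components $D_1$ and $D_2$ of $D$, with intersection numbers
$0<a_1\leq a_2$. Blow up $D_1\cap D_2$. The lifted section has intersection number $a_1$ with the
exceptional divisor, and numbers $0$ and $a_2-a_1$ with the strict transforms of $D_1$ and $D_2$. The
other numbers do not change, so their total sum drops. After finitely many such blow-ups we obtain an
snc pair $(B',D')$ over $(B,D)$, with $B'\setminus D'=B^\circ$, on which $s$ meets exactly one
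component of $D'$. Let $m\geq1$ be the intersection number.

Embed $B'$ into a projective space over $R$. Suppose that its relative dimension is at least two. The
quadrics through $\sbar$ embed $B'_k\setminus\{\sbar\}$, and the two strata through $\sbar$ have
positive dimension. By Bertini's theorem, after enlarging $k$ there is a quadric through $\sbar$ which
is transversal to $B'_k$ and to all strata of $D'_k$. Lift it to a quadric containing the section $s$.
It cuts out an snc pair of smaller dimension.

Repeat this and take the connected component containing $s$. We obtain a smooth projective curve
$C_0\subseteq B'$ over $R$, such that $\Delta_0:=C_0\cap D'$ is finite \'etale over $R$. Its fibres are
geometrically connected, since it has a section. If $t$ is a local equation of $\Delta_0$ at $\sbar$,
then $v(t(s))=m$. Exactly one point $c\in\Delta_0(\Kb)$ has reduction $\sbar$.

\smallskip\noindent\emph{Step (b).}
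Since $\ell\neq p$, the sheaf $R^if_*\bQ_\ell$ is lisse on the $R$-scheme $B^\circ$. As $B^\circ$ is
normal, $V_\ell$ extends to a lisse subsheaf. Let $A$ be the strict henselization of $C_0$ at $\sbar$.
The divisor $t=0$ in $\Spec A$ is regular and its generic point has characteristic zero, so all covers
are tame along it. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, extracting roots of $t$ gives an
isomorphism
\[
\pi_1(\Spec A[1/t])\cong\Pi:=\prod_{\ell'\neq p}\bZ_{\ell'}(1).
\]
The inertia group of the curve $C_{0,\Kb}$ at $c$ maps onto $\Pi$, because $t$ is a uniformizer at $c$.
The inertia group of $K$ at $v$ maps, by means of $s$, onto $m\Pi$, because $v(t(s))=m$.

By assumption $m\Pi$ therefore acts trivially on $V_\ell$. Let $q$ be the prime-to-$p$ part of $m$.
Then the local monodromy of $V$ at $c$ satisfies $T_c^{\,q}=1$.

\smallskip\noindent\emph{Step (c).}
Let $L$ be a line bundle of large degree on $C_0$. After enlarging $k$, choose a general section of
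$L^{\otimes q}(-\Delta_0)$ on the special fibre, and lift it. This gives a section $\theta$ of
$L^{\otimes q}$ whose zero scheme contains $\Delta_0$ and is \'etale over $R$. In a trivialization of
$s^*L$, the element $\theta(s)\in R$ has valuation $m$. Multiplying $\theta$ by a unit, we may assume
that $\theta(s)$ is the $m$-th power of a uniformizer.

Let $C\to C_0$ be the cyclic cover $y^q=\theta$. Since $q$ is invertible in $R$, the curve $C$ is smooth
over $R$, and $\Delta:=\{y=0\}$ is \'etale over $R$. The cover is totally ramified along $\Delta$, so
the fibres of $C$ are geometrically connected. Since $q$ divides $m$, the section $s$ lifts to a
section $s'$ of $C$, whose generic point is not in $\Delta$. The only point of $\Delta(\Kb)$ with the
same reduction as $s'$ is the point above $c$. There the pull-back of $V$ has monodromy
$T_c^{\,q}=1$.

\smallskip\noindent\emph{Step (d).}
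The preimage of $D$ in $C$ is supported on $\Delta$. So we have a morphism of log schemes
$(C,\Delta)\to(B,D)$. Let $W_0$ be the base change of $(\cX,E)$ in the category of fine and saturated
log schemes. It is finite over $\cX\times_BC$, hence projective, and it agrees with $\cX\times_BC$ over
$C\setminus\Delta$. It is log smooth over $(C,\Delta)$, and thus over $R$ with the trivial log
structure. In particular it is log regular (\cite[8.2]{Kato94}).

A quasi-compact log regular scheme has a log blow-up whose characteristic monoids are all free
(\cite[10.4]{Kato94} and \cite[Section 5]{Niziol}). Let $W\to W_0$ be such a blow-up. It is projective
and log \'etale, and it is an isomorphism where the log structure is trivial. By the chart criterion
\cite[3.5]{Kato89}, a log scheme with free characteristic monoids which is log smooth over a base with
trivial log structure is smooth over that base. Hence $W$ is smooth over $R$, and $W\to C$ is smooth
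over $C\setminus\Delta$.

The locus of trivial log structure is dense in $W$, and also in every fibre over $C\setminus\Delta$.
So $W$ has pure dimension, and these fibres map birationally to the corresponding fibres of $f$. By
Remark~\ref{rem:modification}, the pull-back of $M$ to $C_K\setminus\Delta$ is realized on $W$. All
assumptions of Proposition~\ref{prop:curve} hold at $s'$. Therefore $M_s$ has good reduction. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:proof}
Smooth and proper base change shows that (c) implies (b), and clearly (b) implies (a). We prove that
(a) implies (c) by induction on $\dim S$. We may assume that $S$ is connected, so that the total space
$\cX$ of $f$ is integral. It is enough to find a constant for the points of a dense open subset of $S$,
since the complement is a finite union of smooth subschemes of smaller dimension.

We use weak toroidalization (\cite{AK} and \cite[Theorem 1.1]{ADK}). It states that a dominant
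morphism of varieties over a field of characteristic zero becomes, after projective birational
modifications of source and target, a toroidal morphism of smooth varieties with strict normal
crossings divisors. Apply it to an extension of $f$ to projective closures of $\cX$ and $S$. We obtain
a toroidal morphism
\[
f'\colon(\cX',E)\longrightarrow(B,D)
\]
of snc pairs over $\bQ$. Formally locally $f'$ is a dominant monomial map. Its matrix of exponents has
full rank, so \eqref{eq:logsmooth} is locally split injective. Consequently there is an integer $p_0$
such that $f'$ extends to a log smooth morphism of snc pairs over $\bZ[1/p_0!]$.

Choose a dense open subset $S^\circ\subseteq S$ which is identified with an open subset of $B^\circ$,
and over which $\cX'\to\cX$ is birational on all fibres. Pull $\gamma$ back to
$\cX'\times_{S^\circ}\cX'$, and extend it to a cycle $\gamma'$ on $\cX'\times_{B^\circ}\cX'$. By
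Remark~\ref{rem:modification}, the family $(f',i,\gamma')$ on $B^\circ$ has the same fibres as $M$ over
$S^\circ$. Now let $s\in S^\circ(K)$, and let $v$ have residue characteristic $p>p_0$. Base change to
$R$ and Theorem~\ref{thm:log} show that (a) implies (c). \qed

\section{First applications}\label{sec:appl}
We give two situations in which the condition on inertia can be read off from the geometry.

\subsection{Application to families without unipotent monodromy}
Morita's conjecture concerns abelian varieties whose Mumford--Tate group has no non-trivial unipotent
rational points, and asserts that they have potentially good reduction everywhere (see
\cite{Paugam}). The following is an analogue for arbitrary families, with the monodromy group in place
of the Mumford--Tate group.

\begin{corollary}
Let $M$ be as in Theorem~\ref{thm:main}. Assume that on each component of $S(\bC)$ the monodromy group
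of $V$ contains no non-trivial unipotent element. Then there is a constant $p_0$ such that for every
number field $K$ and every $s\in S(K)$, the motive $M_s$ has potentially good reduction at all places
of residue characteristic greater than $p_0$.
\end{corollary}
\begin{proof}
Take the constant constructed in Section~\ref{ssec:proof}. The assumption passes to the strata of $S$,
and from $S^\circ$ to $B^\circ$, since $\pi_1$ of a dense open subset surjects. So we are in the
setting of Section~\ref{ssec:log}, and we may assume that $\sbar\in D$. The operator $T_c$ of Step (b)
is quasi-unipotent by the monodromy theorem, and hence has finite order. Thus $\Pi$ acts on $V_\ell$
through a finite quotient, and so does the inertia group at $v$. The realization of $M_s$ therefore
becomes unramified over a finite extension of $K$. As $p_0$ does not depend on the field,
Theorem~\ref{thm:main} applies over this extension.
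\end{proof}

\subsection{Application to nodal hypersurfaces}
Here the family required in Proposition~\ref{prop:curve} can be written down, and toroidalization is
not needed.

\begin{theorem}\label{thm:node}
Let $p$ be odd and $n$ even. Let $X\subset\bP^{n+1}_K$ be a smooth hypersurface, defined by a form
$F_0$ over $R$. Assume that the reduction $\{\overline F_0=0\}$ has exactly one singular point over
$\kb$, and that it is an ordinary double point. Then $h^n(X)$ has potentially good reduction at $v$.
\end{theorem}
\begin{proof}
We may replace $K$ by any finite extension. Choose a form $F_1$ of the same degree whose reduction
defines a smooth hypersurface, which avoids the node and is transversal to $\{\overline F_0=0\}$. Then
\[
W:=\{F_0+tF_1=0\}\subset\bP^{n+1}_R\times\bP^1_R
\]
is the blow-up of $\bP^{n+1}_R$ in a smooth centre, so it is smooth over $R$. The projection
$f\colon W\to\bP^1_R$ is smooth over the section $t=\infty$.

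On the special fibre, the node is the only critical point of $f$ over $t=0$, and it is non-degenerate.
The critical scheme of $f$ is thus \'etale over $R$ at the node. So there is exactly one critical point
$w\in W(\Kb)$ whose value $c=f(w)$ reduces to $0$. As $X$ is smooth, $c\neq0$. Extend $K$ so that
$w\in W(R)$ and $-c=s^2$ for some $s\in R$.

Let $W'\to\bP^1_R$ be the base change of $f$ along $t=c+y^2$. This cover is \'etale away from $y=0$ and
$y=\infty$. Hence $W'$ is smooth over $R$ outside the section $(w,0)$. Near this section, $W'$ is the
hypersurface $y^2-(f-c)=0$ in a smooth $R$-scheme. The equation vanishes to order two along the
section, with a quadratic part which is non-degenerate over $R$. So the blow-up $W''$ of $W'$ in this
section is smooth and projective over $R$.

The only critical value of $W''_{\Kb}\to\bP^1_{\Kb}$ with reduction $0$ is $y=0$. The monodromy on
$H^n$ at this point is the square of the monodromy of $f$ at $c$. Since $n$ is even, this square is
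trivial by the Picard--Lefschetz formula. The fibre of $W''$ over $y=s$ is $X$, and $\sbar=0$.
Proposition~\ref{prop:curve}, with $\gamma$ the diagonal, shows that $h^n(X)$ has good reduction.
\end{proof}

\begin{thebibliography}{KLSV18}

\bibitem[ADK13]{ADK}
Dan Abramovich, Jan Denef, and Kalle Karu.
\newblock Weak toroidalization over non-closed fields.
\newblock {\em Manuscripta Math.}, 142:257--271, 2013.

\bibitem[AK00]{AK}
Dan Abramovich and Kalle Karu.
\newblock Weak semistable reduction in characteristic 0.
\newblock {\em Invent. Math.}, 139:241--273, 2000.

\bibitem[And96]{Andre}
Yves Andr\'e.
\newblock Pour une th\'eorie inconditionnelle des motifs.
\newblock {\em Publ. Math. IH\'ES}, 83:5--49, 1996.

\bibitem[BBD82]{BBD}
Alexander Beilinson, Joseph Bernstein, and Pierre Deligne.
\newblock Faisceaux pervers.
\newblock {\em Ast\'erisque}, 100, 1982.

\bibitem[BH89]{BH}
Frits Beukers and Gert Heckman.
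\newblock Monodromy for the hypergeometric function ${}_nF_{n-1}$.
\newblock {\em Invent. Math.}, 95:325--354, 1989.

\bibitem[CvS18]{CvS}
S{\l}awomir Cynk and Duco van Straten.
\newblock A special Calabi--Yau degeneration with trivial monodromy.
\newblock arXiv:1812.01622, 2018.

\bibitem[Del71]{Deligne}
Pierre Deligne.
\newblock Th\'eorie de Hodge, II.
\newblock {\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem[Den16]{Denef}
Jan Denef.
\newblock Geometric proofs of theorems of Ax--Kochen and Er\v{s}ov.
\newblock {\em Amer. J. Math.}, 138:181--199, 2016.

\bibitem[GL96]{GL}
Ofer Gabber and Fran\c{c}ois Loeser.
\newblock Faisceaux pervers $\ell$-adiques sur un tore.
\newblock {\em Duke Math. J.}, 83:501--606, 1996.

\bibitem[Kat89]{Kato89}
Kazuya Kato.
\newblock Logarithmic structures of Fontaine--Illusie.
\newblock In {\em Algebraic Analysis, Geometry, and Number Theory}, pages 191--224. Johns Hopkins
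University Press, 1989.

\bibitem[Kat94]{Kato94}
Kazuya Kato.
\newblock Toric singularities.
\newblock {\em Amer. J. Math.}, 116:1073--1099, 1994.

\bibitem[Katz12]{Katz}
Nicholas~M. Katz.
\newblock {\em Convolution and Equidistribution}, volume 180 of {\em Annals of Mathematics Studies}.
\newblock Princeton University Press, 2012.

\bibitem[KLSV18]{KLSV}
J\'anos Koll\'ar, Radu Laza, Giulia Sacc\`a, and Claire Voisin.
\newblock Remarks on degenerations of hyper-K\"ahler manifolds.
\newblock {\em Ann. Inst. Fourier}, 68:2837--2882, 2018.

\bibitem[Kr\"a14]{Kraemer}
Thomas Kr\"amer.
\newblock Perverse sheaves on semiabelian varieties.
\newblock {\em Rend. Semin. Mat. Univ. Padova}, 132:83--102, 2014.

\bibitem[LM18]{LM}
Christian Liedtke and Yuya Matsumoto.
\newblock Good reduction of K3 surfaces.
\newblock {\em Compos. Math.}, 154:1--35, 2018.

\bibitem[LN24]{LN}
Luigi Lunardon and Johannes Nicaise.
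\newblock Birational invariance of motivic zeta functions of $K$-trivial varieties, and obstructions to
smooth fillings.
\newblock arXiv:2401.17772, 2024.

\bibitem[Niz06]{Niziol}
Wies{\l}awa Nizio{\l}.
\newblock Toric singularities: log-blow-ups and global resolutions.
\newblock {\em J. Algebraic Geom.}, 15:1--29, 2006.

\bibitem[Pau04]{Paugam}
Fr\'ed\'eric Paugam.
\newblock Galois representations, Mumford--Tate groups and good reduction of abelian varieties.
\newblock {\em Math. Ann.}, 329:119--160, 2004.

\bibitem[Ser94]{Serre}
Jean-Pierre Serre.
\newblock Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations
$\ell$-adiques.
\newblock In {\em Motives}, Proc. Symp. Pure Math. 55, Part 1, pages 377--400. American Mathematical
Society, 1994.

\bibitem[SGA1]{SGA1}
Alexander Grothendieck.
\newblock {\em Rev\^etements \'etales et groupe fondamental}, volume 224 of {\em Lecture Notes in
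Mathematics}.
\newblock Springer, 1971.

\bibitem[ST68]{ST}
Jean-Pierre Serre and John Tate.
\newblock Good reduction of abelian varieties.
\newblock {\em Ann. of Math. (2)}, 88:492--517, 1968.

\bibitem[Voi90]{Voisin}
Claire Voisin.
\newblock D\'eg\'en\'erations de Lefschetz et variations de structures de Hodge.
\newblock {\em J. Differential Geom.}, 31:527--534, 1990.

\end{thebibliography}
\end{document}
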